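\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\s}{\mathbf s}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Multipliers versus geometric control]
{Stabilization of the cubic wave equation uniformly in the data:
multipliers versus geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large real solutions of the locally damped cubic wave equation
\[
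u_{tt}-\Delta u+u+u^3+a(x)u_t=0\quad\text{on }\M\times\,]0,\infty[,
\]
where $\M$ is a compact three-dimensional manifold without boundary. Under the geometric control condition the energy is known to decay exponentially, with constants depending on the size of the data. Joly and Laurent left open whether this dependence can be removed. We prove that it cannot. On the flat torus there is a smooth damping satisfying the geometric control condition for which, in any prescribed time, some solutions lose an arbitrarily small fraction of their energy. The decay is uniform, on every $\M$, if some vector field has positive definite derivative on $\{a=0\}$. For Gevrey dampings on the torus whose zero set is the product of a planar set and a proper subset of the circle, this multiplier condition is necessary and sufficient.
\end{abstract}
\maketitle

\section{Introduction}

Let $\M$ be a smooth compact connected Riemannian manifold of dimension three, without boundary, and let $a\ge0$ be a continuous function on $\M$. We consider the real solutions of
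\begin{equation}\label{eq}
\left\{
\begin{array}{l}
u_{tt}-\Delta u+u+u^3+a(x)u_t=0\quad\text{on }\M\times\,]0,\infty[,\\
u(0)=u^0,\quad u_t(0)=u^1,
\end{array}\right.
\end{equation}
and ask when their energy satisfies
\begin{equation}\label{UD}
E(t)\le Ce^{-\gamma t}E(0),\qquad t\ge0,
\end{equation}
with constants $C,\gamma>0$ that are the same for all solutions. We call this property \emph{uniform decay}.

For the linear equation the answer is the geometric control condition of Rauch and Taylor \cite{RT} and Bardos, Lebeau and Rauch \cite{BLR}: every geodesic must enter the damped region. For semilinear equations in a Euclidean domain, damped near the boundary, Zuazua \cite{Z} obtained uniform decay by the multiplier method, for a class of superlinear terms that includes $u^3$. Dehman, Lebeau and Zuazua \cite{DLZ} reached all subcritical powers, with constants depending on a bound for $E(0)$. Joly and Laurent \cite{JL} then proved decay of the latter kind under the geometric control condition alone, for analytic nonlinearities. In the remarks following their main theorems they state as an open problem whether the constant can be made independent of $E(0)$, and they return to the question in \cite{JL2}. Later work in this direction concerns weak trapping \cite{JL3} and unique continuation in the geometric control time \cite{LL}.

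The multiplier method was carried over to closed surfaces of $\R^3$ by Cavalcanti, Domingos Cavalcanti, Fukuoka and Soriano \cite{CDFS}. On a closed surface no vector field is expanding everywhere, and their idea is to require this only on the undamped pieces. They use the tangential part of $m=x-x^0$, whose derivative is $I+(m\cdot\nu)B$, with $\nu$ the normal and $B$ the shape operator. It is positive on nearly umbilical pieces where $m\cdot\nu\le0$ and the mean curvature is nonpositive. The unfavourable terms from the rest of the surface are absorbed by the damping, through a second multiplier containing a cut-off. Conditions of multiplier type are stronger than geometric control (see Miller \cite{Mi}), and for linear waves they are not needed.

Two questions thus present themselves. \emph{Does the geometric control condition imply uniform decay for \eqref{eq}? If not, which condition takes its place?}

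We answer the first question in the negative, on the flat torus. As for the second, we show that the existence of a vector field which is expanding on the undamped set is always sufficient, and that it is also necessary for a class of dampings on the torus.

The idea of \cite{CDFS} is used in both directions. Sufficiency is a short adaptation of the computations in \cite{CDFS,Z}, and the main work lies in the converse. If no multiplier exists, duality provides a network of segments in equilibrium, that is, a stationary one-dimensional varifold \cite{AA}, close to the undamped set. A linear wave cannot follow such a network around its corners. Large waves can, because they exchange momentum by four-wave interactions at the vertices. We arrange these interactions in generations of resonant frequencies, as Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} did for the Schr\"odinger equation. They are switched on and off by a potential, which is produced through the cubic term by an auxiliary wave of negligible energy. The high-frequency limit is justified in the Wiener algebra, following Joly, M\'etivier and Rauch \cite{JMR}, with a time-dependent Gevrey weight of the kind used in \cite{FT}.

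Section 2 fixes the notation and the assumptions. The results are stated in Section 3 and proved in Section 4.

\section{Statement of Problem}

For $(u^0,u^1)\in H^1(\M)\times L^2(\M)$, problem \eqref{eq} has a unique solution
$u\in C(\R_+;H^1(\M))\cap C^1(\R_+;L^2(\M))$. Its energy
\[
E(t)=\int_\M\Big[\frac12\big(u_t^2+|\nabla u|^2+u^2\big)+\frac14u^4\Big]d\M
\]
satisfies
\begin{equation}\label{diss}
E(t_2)-E(t_1)=-\int_{t_1}^{t_2}\!\!\int_\M a\,u_t^2\,d\M\,dt .
\end{equation}
We write $\M_0=\{x\in\M;\ a(x)=0\}$ and compare two conditions on this set.

\begin{ass}[Geometric control]\label{gcc}
The set $\M_0$ contains no complete geodesic.
\end{ass}

By compactness, this holds if and only if there are $L,a_0>0$ such that every geodesic of length $L$ meets $\{a>a_0\}$.

A \emph{multiplier} for a compact subset $K$ of a Riemannian manifold is a smooth vector field $q$ on the manifold such that
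\[
\nabla q(X,X):=\nabla_Xq\cdot X>0
\]
for every nonzero tangent vector $X$ at a point of $K$.

\begin{ass}[Multiplier condition]\label{mc}
The set $\M_0$ admits a multiplier.
\end{ass}

Assumption \ref{mc} implies Assumption \ref{gcc}, because along a unit speed geodesic $c$ in $\M_0$ the bounded function $q\cdot\dot c$ has derivative bounded below by a positive constant. We shall use the following case of \cite[Theorem 1.1]{JL}.

\begin{theorem}[Joly and Laurent]\label{thJL}
Under Assumption \ref{gcc}, for every $E_*>0$ there are $C,\gamma>0$ such that \eqref{UD} holds for all solutions with $E(0)\le E_*$.
\end{theorem}

The converse results concern the flat torus. We put $\T=\R/2\pi\Z$ and write $x=(x',x_3)\in\T^2\times\T$.

\begin{ass}\label{gev}
$\M=\T^3$, and $\sum_{\xi\in\Z^3}|\hat a(\xi)|e^{|\xi|^\alpha}<\infty$ for some $\alpha\in\,]1/2,1[$.
\end{ass}

This Gevrey class contains nonnegative bump functions with arbitrarily small support. By summing such functions one sees that every closed subset of $\T^3$ is the zero set of a damping satisfying Assumption \ref{gev}.

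\section{Main Results}

\begin{theorem}\label{th1}
Under Assumption \ref{mc}, problem \eqref{eq} has uniform decay.
\end{theorem}

\begin{theorem}\label{th2}
Let Assumption \ref{gev} hold, and suppose that
\[
K=\{x'\in\T^2;\ a(x',0)=0\}
\]
admits no multiplier on $\T^2$. Then for every $T>0$ there is a sequence of real solutions of \eqref{eq}, with smooth initial data, whose energies satisfy
\[
E_n(0)\longrightarrow\infty,\qquad \frac{E_n(T)}{E_n(0)}\longrightarrow1 .
\]
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} Let Assumption \ref{gev} hold and let $\M_0=K\times J$, where $0\in J\subsetneq\T$. Then uniform decay holds if and only if Assumption \ref{mc} does.

{\rm(ii)} There is a nonnegative $a\in C^\infty(\T^3)$ which satisfies the geometric control condition and for which the conclusion of Theorem \ref{th2} holds. In particular, geometric control does not imply uniform decay.
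\end{corollary}

\begin{remark}\rm
Theorem \ref{th2} excludes every estimate $E(t)\le\varphi(t)E(0)+C$ with $\varphi(t)\to0$. So there is also no uniform exponential rate of approach to an absorbing ball, a property discussed in \cite{JL2}.
\end{remark}

\section{Proof of Main Results}

\subsection{Preliminaries}

We shall repeatedly use the following consequence of Gronwall's inequality and the usual continuation argument.

\begin{lemma}\label{gron}
Let $S(t,s)$ be a strongly continuous evolution family on a Banach space, with $\|S(t,s)\|\le M$ for $0\le s\le t\le T$. Let $G(t,y)$ be piecewise continuous in $t$ and Lipschitz on $\|y\|\le R+1$ with constant $\lambda(t)$, where $\int_0^T\lambda\le M$. Suppose that a continuous function $y^a$, with $\|y^a\|\le R$, satisfies
\[
y(t)=S(t,0)y_0+\int_0^tS(t,s)G(s,y(s))\,ds
\]
up to an error of norm at most $\eps<e^{-M^2}$. Then this equation has a solution on $[0,T]$, and $\|y-y^a\|\le\eps e^{M^2}$.
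\end{lemma}

On $\R^{1+d}$ we use the Minkowski product $\langle(\omega,k),(\omega',k')\rangle=\omega\omega'-k\cdot k'$. A vector $\ell$ is null, timelike or spacelike according as $\langle\ell,\ell\rangle$ is zero, positive or negative. Let
\[
\C=\{(|k|,k);\ k\in\R^2\setminus\{0\}\}.
\]
If $\s\in\R^{1+2}$ is timelike with positive first component, the vectors $\ell\in\C$ with $\s-\ell\in\C$ form the ellipse
\[
\C(\s)=\{\ell\in\C;\ 2\langle\ell,\s\rangle=\langle\s,\s\rangle\},
\]
which meets each ray of $\C$ once. A \emph{move} on an ordered list of vectors of $\C$ replaces two non-parallel entries by two vectors of $\C$ with the same sum. Moves are reversible.

\begin{lemma}\label{moves}
Two lists of $m\ge2$ vectors of $\C$ with the same timelike sum $\s$ are connected by finitely many moves.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=2$ being trivial. Let $m\ge3$. After at most one move, the first $m-1$ entries of a list are not all parallel. The last entry then lies in the connected set
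\[
D=\{\ell\in\C;\ 2\langle\ell,\s\rangle<\langle\s,\s\rangle\}.
\]
By induction, lists with the same last entry in $D$ are connected. Hence moves define an equivalence relation on $D$, and it suffices to show that its classes are open.

Given $\ell\in D$ and a ray $e$ of $\C$ not containing $\ell$, let $\ell^e$ be the point of $\C(\s-\ell)$ on $e$. Dividing $\s-\ell-\ell^e$ into $m-2$ equal parts gives a list that ends with $\ell^e,\ell$. So $\ell$ is equivalent to all nearby points of the ellipse $\C(\ell+\ell^e)$. This ellipse depends smoothly on $\ell$, and its tangent at $\ell$ is orthogonal to $\ell$ and $e$. Three distinct rays of $\C$ span $\R^{1+2}$, so two choices of $e$ give independent tangents. Using these two choices in succession, we reach a neighborhood of $\ell$ by the inverse function theorem.
\end{proof}

\subsection{An identity. Proof of Theorem \ref{th1}}

Let $q$ be a smooth vector field and $\sigma$ a smooth function. Put $\zeta=\frac12\dv q-\sigma$ and $Qu=q\cdot\nabla u+\zeta u$. Multiplying \eqref{eq} by $Qu$ and integrating by parts gives
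\begin{equation}\label{id}
\begin{aligned}
0={}&\Big[\int_\M u_t\,Qu\Big]_0^T
+\int_0^T\!\!\int_\M\Big\{a\,u_t\,Qu-\Big(\sigma+\frac12\Delta\zeta\Big)u^2\Big\}\\
&+\int_0^T\!\!\int_\M\Big\{\sigma u_t^2+\nabla q(\nabla u,\nabla u)-\sigma|\nabla u|^2
+\Big(\frac14\dv q-\sigma\Big)u^4\Big\}.
\end{aligned}
\end{equation}
By density this holds for all finite energy solutions, since $u^3\in C(\R_+;L^2)$.

Let $q$ be a multiplier for $\M_0$. There are $\eps>0$ and a neighborhood $\mathcal O$ of $\M_0$ on which $\nabla q(X,X)\ge3\eps|X|^2$, hence $\dv q\ge9\eps$. Take a smooth function $0\le b\le1$ which vanishes near $\M_0$ and equals $1$ outside $\mathcal O$. Then $b\le Ca$. With $\sigma=\eps-Ab$ and $A$ large, the last integrand in \eqref{id} is at least
\[
\eps\big(u_t^2+|\nabla u|^2+u^4\big)-Ca\,u_t^2 .
\]
Moreover $|\int a\,u_tQu|\le\eps E+C\int a\,u_t^2$ and $\int u^2\le C\sqrt E$. Using \eqref{diss} we find
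\[
TE(T)\le\int_0^TE\,dt\le C_1E(0)+C_1T\sqrt{E(0)},
\]
where $C_1$ is independent of $T$ and of the solution. Thus $E(4C_1)\le E(0)/2$ whenever $E(0)\ge16C_1^2$. Smaller energies are covered by Theorem \ref{thJL}. So there is one time $T_0$ such that $E(T_0)\le E(0)/2$ for all solutions, and \eqref{UD} follows by iteration. \qed

\subsection{Nets and collisions}

We now assume the hypotheses of Theorem \ref{th2} and fix $T>0$ and $\eps\in\,]0,1[$. In this subsection and the next, $x$ denotes a point of $\T^2$ and $a^0(x)=a(x,0)$.

A \emph{balanced net} is a nonempty finite graph in $\T^2$, with straight edges $e$ and weights $\omega_e>0$, such that at each vertex $v$
\[
\sum_{e\ni v}\omega_e\,\mathbf t_{e,v}=0 .
\]
Here $\mathbf t_{e,v}$ is the unit vector leaving $v$ along $e$. By subdivision we may assume that all edges have length $L_e<1$. Distinct edges at a vertex then lead to distinct vertices.

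\begin{lemma}\label{net}
Either $K$ contains a complete geodesic, or every neighborhood of $K$ contains a balanced net.
\end{lemma}

\begin{proof}
The symmetric parts of the matrices $\nabla q|_K$ form a linear space of continuous matrix fields on $K$ which misses the open convex cone of positive definite fields. By the Hahn--Banach theorem there is a nonzero positive semidefinite matrix-valued measure $\Sigma$, supported in $K$, with $\dv\Sigma=0$. If $\Sigma(\T^2)$ has rank one, then $\Sigma=\rho\,\mathbf t\otimes\mathbf t$ with $\mathbf t$ constant and $\mathbf t\cdot\nabla\rho=0$. The support of $\rho$ is then a union of complete geodesics.

Otherwise we lift $\Sigma$ to $\R^2$ and introduce its Airy stress function. By Fourier series,
\[
\Sigma=\begin{pmatrix}\partial_{22}\psi&-\partial_{12}\psi\\-\partial_{12}\psi&\partial_{11}\psi\end{pmatrix},
\qquad \psi(x)=\tfrac12x\cdot Ax+\text{a periodic function},
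\]
with $A$ positive definite. The function $\psi$ is convex, and locally affine outside the lift of $K$. Let $n$ be a large integer. At each point $y$ of the grid $\frac{2\pi}n\Z^2$ choose a supporting affine function of $\psi$, with slope $g(y)$ such that $g(y)-Ay$ is periodic. Its value at $x$ is
\[
\tfrac12x\cdot Ax-\tfrac12(x-y)\cdot A(x-y)+O(1+|x-y|).
\]
Hence the supremum $\psi_n$ of these functions is locally a finite maximum, and its regions of affinity form a periodic tiling by bounded polygons.

Weight each edge of the tiling by the modulus of the jump of $\nabla\psi_n$. Around a vertex the jumps add up to zero. Each jump is normal to its edge and, by convexity, points in the direction of crossing. Rotating by a right angle gives the balance condition. Finally, if $\operatorname{dist}(x,K)>4\pi/n$, then $\psi$ is affine on an open disc about $x$ that contains a grid point, so $\psi_n=\psi$ on this disc. Thus the net lies within distance $4\pi/n$ of $K$.
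\end{proof}

A \emph{scheme} consists of finitely many particles $j$, with vectors $\ell_j=(|k_j|,k_j)\in\C$ and velocities $v_j=k_j/|k_j|$, together with an ordered list of collisions at times $0<t_1\le\dots\le t_I<T$. Each collision involves four distinct particles. When one collision is under discussion, we call its two \emph{parents} $1,2$ and its two \emph{products} $3,4$, and we write $\sum\pm f_j=f_1+f_2-f_3-f_4$. We require that:
\begin{itemize}
\item $\ell_1+\ell_2=\ell_3+\ell_4$, and this vector is timelike;
\item the products occur in no earlier collision;
\item the parents do not occur together in an earlier collision.
\end{itemize}

An \emph{evolution} of the scheme is a family of densities $n_j(t,x)\ge0$, continuous in $x$, which solve
\[
(\partial_t+v_j\cdot\nabla+a^0)\,n_j=0
\]
between collisions. At collision $\nu$, a function $c_\nu(x)$ is subtracted from $n_1,n_2$ and added to $n_3,n_4$. We call the evolution \emph{efficient} if
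\[
\sum_j|k_j|\int n_j(T)\,dx>(1-\eps)\sum_j|k_j|\int n_j(0)\,dx .
\]

\begin{lemma}\label{greedy}
Some scheme has an efficient evolution with $c_\nu=\min(n_1,n_2)$ at every collision.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $e^{-\eta T}>1-\eps$. If $K$ contains a complete geodesic, a single particle concentrated near it suffices. Otherwise take a balanced net whose $2\rho$-neighborhood lies in $\{a^0<\eta\}$, for some small $\rho>0$. Fix a nonzero smooth $\phi\ge0$ supported in $|x|<\rho$. Let $0<h<\rho$ and $J_e=\lceil L_e/h\rceil$.

At every time $ih$, $i\in\Z$, let each vertex $v$ emit along each adjacent edge $e$ a particle with $k=\omega_e\mathbf t_{e,v}$. It is absorbed by the other endpoint at time $(i+J_e)h$. Its nominal position $x_j(t)$ moves with velocity $v_j$, and overshoots that endpoint by less than $h$.

At each vertex and time $ih$, the absorbed vectors $(\omega_e,-\omega_e\mathbf t_{e,v})$ and the emitted vectors $(\omega_e,\omega_e\mathbf t_{e,v})$ have the same timelike sum. Connect the two lists by a shortest sequence of moves (Lemma \ref{moves}), and regard each move as a collision creating two new particles. Every entry is changed at least once. Two products of one move are not the two parents of a later move of the sequence, since these moves could be merged. Nor can they be parents together at a later time, since particles emitted together are absorbed at different vertices. Keeping the collisions with $0<ih<T$, we obtain a scheme.

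Give the density $\phi(x-x_j(0))$ to each particle in flight just after time $0$, and the density $0$ to the others. We claim that every particle in flight satisfies
\[
n_j(t,x)\ge e^{-\eta t}\phi(x-x_j(t))-Ch,
\qquad C=\|\nabla\phi\|_\infty\big(1+T/\min_eL_e\big).
\]
A bound of this form is preserved during a flight, because $a^0<\eta$ where $\phi(x-x_j(t))\neq0$. At a vertex, each emitted density is at least the minimum of the absorbed ones, and recentering $\phi$ increases the error by at most $h\|\nabla\phi\|_\infty$. Along any chain of ancestors this happens at most $1+T/\min L_e$ times, which proves the claim.

The sum of $|k_j|$ over the particles in flight is constant. The ratio of final to initial energy is therefore at least $e^{-\eta T}-O(h)$, and we take $h$ small.
\end{proof}

Let $\mathbb K$ be the set of vectors of $\Z^2$ whose coordinates have odd sum.

\begin{lemma}\label{generic}
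There is a scheme with an efficient evolution such that:
\begin{enumerate}
\item[(G1)] the $k_j$ belong to $\mathbb K$ and are pairwise linearly independent;
\item[(G2)] $\ell_i+\ell_j-\ell_l$ is null only if $l\in\{i,j\}$, or if $\{i,j\}$ is the pair of parents or of products of a collision and $l$ belongs to the other pair;
\item[(G3)] $d_\nu:=\frac12\sum\pm|k_j|^{-1}\neq0$ for each collision $\nu$;
\item[(G4)] the times $t_\nu$ are distinct, the functions $n_j(0)$ and $c_\nu$ are smooth, and $0<c_\nu<\min(n_1,n_2)$. Moreover $n_j(0)\equiv0$ if $j$ is the particle $4$ of a collision, and $n_j(0)>0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We perturb the scheme of Lemma \ref{greedy}. Call $(|k|,k)\in\C\cap\mathbb Q^3$ \emph{admissible} if some odd multiple of $k$ belongs to $\mathbb K$. This condition is open for the $2$-adic topology. Admissible vectors are dense in $\C$: take $\lambda(1+r^2,1-r^2,2r)$, where $\lambda>0$ is a quotient of odd integers and $r$ has even numerator and odd denominator.

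We replace the $\ell_j$ by nearby admissible vectors, keeping pairwise linear independence and (G2) among those already chosen. If $i=j\ne l$, (G2) follows from linear independence. For distinct indices it concerns the vanishing of
\[
F_{ijl}=\langle\ell_i,\ell_j\rangle-\langle\ell_i,\ell_l\rangle-\langle\ell_j,\ell_l\rangle .
\]
We first treat, one at a time, the particles that are not products. Each has only to avoid finitely many curves of $\C$.

Next we take the collisions in order. The parents have been chosen, and we must choose $\ell_3\in\C(\s)$, where $\s=\ell_1+\ell_2$, and put $\ell_4=\s-\ell_3$. The ellipse $\C(\s)$ has a rational parametrization $\ell(r)$, defined over $\mathbb Q$, with $\ell(0)=\ell_1$. If $n$ is large and $r=2^nr'$, where $r'$ has odd denominator, then $\ell(r)$ and $\s-\ell(r)$ are $2$-adically close to $\ell_1$ and $\ell_2$. Admissible choices are therefore dense in the ellipse.

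Linear independence excludes finitely many of them, because $k_1+k_2\ne0$. For the same reason $|k_3|$ is not constant on $\C(\s)$, so (G3), which means $|k_3|\notin\{|k_1|,|k_2|\}$, also excludes finitely many.

Consider now (G2). If $\{i,j\}=\{3,4\}$, the vector in question is $\ell_1+\ell_2-\ell_l$. By induction and the rule on parents, it is null only for $l\in\{1,2\}$. In the other new cases, since $\langle\ell_3,\ell_4\rangle=\langle\ell_1,\ell_2\rangle$, we have $F_{ijl}=\pm\langle\ell_3,w\rangle+\text{const}$. Here $w$ is a difference of two earlier vectors, or twice an earlier vector, or a sum of two earlier vectors. Such a function has at most two zeros on $\C(\s)$ unless $w\in\R\s$. The first two kinds of $w$ are spacelike and nonzero null, so only $w=\ell_i+\ell_j=\lambda\s$ remains. In that case $F_{ijl}=(\lambda^2-\lambda)\langle\ell_1,\ell_2\rangle$, which vanishes only if $\ell_i+\ell_j=\s$. Then $\ell_1+\ell_2-\ell_i$ is null, and as before $\{i,j\}=\{1,2\}$, which (G2) allows.

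Since $\C(\s)$ depends continuously on $\s$, the new vectors can be taken as close to the old ones as we wish. Multiplying all of them by one odd positive integer gives (G1), without changing velocities or energy ratios.

Finally, the densities at time $T$ depend continuously, in the uniform norm, on the velocities, the times, the initial densities and the differences $\min(n_1,n_2)-c_\nu$. In Lemma \ref{greedy} all products had initial density zero. So (G4) can be achieved, collision by collision, by arbitrarily small changes, and efficiency is preserved.
\end{proof}

\subsection{A planar resonant system}

For a family $z=(z_k)_{k\in\mathbb K}$ and $\ell=(|k|,k)$, write $z_\ell=z_k$ and $z_{-\ell}=\bar z_k$. Put $v_k=k/|k|$ and
\[
R_k(z)=\sum_{\ell+\ell'+\ell''=(|k|,k)}z_\ell\,z_{\ell'}z_{\ell''},
\]
the sum being over ordered triples of vectors $\pm(|k'|,k')$, $k'\in\mathbb K$. For a real potential $W(t,x)$ we consider
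\begin{equation}\label{planar}
2|k|\Big(\partial_t+v_k\cdot\nabla+\frac{a^0}2\Big)z_k=-i\big(R_k(z)+Wz_k\big),
\qquad z(0)=\chi z^0 .
\end{equation}
The parameter $\chi\in[0,1]$ will later be the value of a cut-off. We treat it as an additional variable and work in
\[
\mathcal X=\ell^1\big(\mathbb K;C(\T^2\times[0,1])\big),
\]
where $R$ is Lipschitz on bounded sets.

\begin{proposition}\label{prop-planar}
There are a smooth $W>0$ on $\R\times\T^2$ and a smooth $z^0$ with finitely many nonzero components such that \eqref{planar} has a solution in $C([0,T];\mathcal X)$ and, for $\chi=1$,
\begin{equation}\label{eff}
\sum_k|k|^2\|z_k(T)\|_{L^2}^2>(1-\eps)\sum_k|k|^2\|z^0_k\|_{L^2}^2 .
\end{equation}
\end{proposition}

\begin{proof}
We use the scheme and the evolution of Lemma \ref{generic}.

\smallskip
\noindent\emph{Step 1: a system in which the interactions are switched on briefly.}
Let numbers $S_\nu>0$ and smooth real functions $V_\nu(s,x)$ be given; they are chosen in Step 2. For small $\tau>0$ the intervals $I_\nu=[t_\nu,t_\nu+\tau S_\nu]$ are disjoint and contained in $]0,T[$. Let $V=V_\nu((t-t_\nu)/\tau,x)$ on $I_\nu$, and $V=0$ elsewhere. Consider
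\begin{equation}\label{gated}
2|k_j|\Big(\partial_t+v_j\cdot\nabla+\frac{a^0}2\Big)b_j
=-\frac i\tau\Big[\big(V+P_j(b)\big)b_j+6B_j(b)\Big],
\end{equation}
with $b_j(0)=\chi\sqrt{n_j(0)/|k_j|}$ and $P_j(b)=6\sum_l|b_l|^2-3|b_j|^2$. On $I_\nu$, for the four particles of collision $\nu$,
\[
B_1=\bar b_2b_3b_4,\quad B_2=\bar b_1b_3b_4,\quad
B_3=b_1b_2\bar b_4,\quad B_4=b_1b_2\bar b_3 ,
\]
and $B_j=0$ in all other cases.

We write $b_j=e^{i\theta_j/\tau}\beta_j$, with $\theta_j$ real and $\theta_j(0)=0$. Outside the intervals $I_\nu$, system \eqref{gated} is solved by
\begin{equation}\label{off}
\Big(\partial_t+v_j\cdot\nabla+\frac{a^0}2\Big)\beta_j=0,\qquad
(\partial_t+v_j\cdot\nabla)\theta_j=-\frac{P_j(\beta)}{2|k_j|}.
\end{equation}
At time $t_\nu$ we have $\beta_4=0$ by (G4), so we may redefine $\theta_4$ as $\theta_1+\theta_2-\theta_3$. On $I_\nu$ we keep all the $\theta_j$ independent of time. With $s=(t-t_\nu)/\tau$, system \eqref{gated} becomes
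\begin{equation}\label{on}
\begin{gathered}
\partial_s\beta_j+\tau\Big(v_j\cdot\nabla+\frac{a^0}2\Big)\beta_j
=-i\sigma_j\beta_j-\frac{3i}{|k_j|}B_j(\beta),\\
\sigma_j=v_j\cdot\nabla\theta_j+\frac{V_\nu+P_j(\beta)}{2|k_j|}.
\end{gathered}
\end{equation}

For $\tau=0$, \eqref{on} is an ordinary differential system with parameters $(x,\chi)$. It conserves $\sum|k_j||\beta_j|^2$, so its solutions are global and smooth. Thus \eqref{off} and \eqref{on} define a limit process for $\tau=0$, with jumps at the times $t_\nu$. We apply Lemma \ref{gron} to \eqref{on} for $\nu=1,\dots,I$ in succession, in the spaces $C([0,1];C^r(\T^2))$, losing one derivative each time. It follows that, for small $\tau$, \eqref{gated} has a solution on $[0,T]$ for all $\chi$, and that $\beta_j(T)$ converges uniformly to its value in the limit process. This solution is piecewise smooth, since its derivatives solve linear systems.

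\smallskip
\noindent\emph{Step 2: choice of $S_\nu$ and $V_\nu$.}
We choose them inductively so that the limit process with $\chi=1$ satisfies $|k_j||\beta_j|^2=n_j$. This identity is preserved by \eqref{off}, so we only have to produce the jump $c_\nu$.

For the four particles of the collision write $\beta_j=r_je^{i\vartheta_j}$, $\psi=\sum\pm\vartheta_j$ and $\Pi=r_1r_2r_3r_4$. Let $n_1,n_2,n_3>0$ be the densities just before the collision. System \eqref{on} with $\tau=0$ holds if
\[
\big(|k_j|r_j^2\big)_{j=1}^4=\big(n_1-\rho^2,\ n_2-\rho^2,\ n_3+\rho^2,\ \rho^2\big),
\]
where $\rho\ge0$, $\rho(0)=0$, and
\begin{gather}
\partial_s\rho=g(\rho)\sin\psi,\qquad
g(\rho)=3\bigg(\frac{(n_1-\rho^2)(n_2-\rho^2)(n_3+\rho^2)}{|k_1||k_2||k_3||k_4|}\bigg)^{1/2},\label{rho}\\
\partial_s\vartheta_j=-\sigma_j-\frac{3\Pi\cos\psi}{|k_j|r_j^2}.\label{phase}
\end{gather}
The other $\beta_j$ have constant modulus.

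The function $\varsigma(x)=\int_0^{\sqrt{c_\nu(x)}}d\rho/g(\rho)$ is smooth and positive, by (G4). Fix a smooth $\Psi:[0,\infty[\,\to[0,\pi/2]$, equal to $\pi/2$ near $0$ and to $0$ on $[2,\infty[$, with $\int_0^\infty\sin\Psi=1$. We prescribe
\[
\psi(s,x)=\Psi\big(s/\varsigma(x)\big),\qquad S_\nu=2\max\varsigma .
\]
Then \eqref{rho} has a smooth solution, positive for $s>0$, with $\rho(S_\nu)^2=c_\nu$. The last term of \eqref{phase} is smooth, because $\cos\psi=0$ near $s=0$. We define $V_\nu$ by the equation
\[
\partial_s\psi=-\sum\pm\Big(\sigma_j+\frac{3\Pi\cos\psi}{|k_j|r_j^2}\Big),
\]
in which it has the coefficient $-d_\nu\neq0$. Since $\beta_4(0)=0$, we are free to choose $\vartheta_4(0)$ so that $\sum\pm\vartheta_j(0)=\pi/2$. The phases given by \eqref{phase} then satisfy $\sum\pm\vartheta_j=\psi$, and we have the required solution.

We now fix $\tau$ so small that the solution $b$ of \eqref{gated} satisfies the analogue of \eqref{eff}.

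\smallskip
\noindent\emph{Step 3: switching by means of a large potential.}
We attach a vector $\lambda_j\in\Z^2$ to each particle, with $\lambda_j=0$ if $j$ is not a product. At collision $\nu$ we choose $\lambda_3$ and put
\[
\lambda_4=\lambda_1+\lambda_2-\lambda_3,\qquad
w_\nu=-d_\nu^{-1}\sum\pm v_j\cdot\lambda_j .
\]
As $v_3\ne v_4$, we can arrange that $1<w_1<\dots<w_I$. Let $W_0(t)=w_\nu$ on $I_\nu$ and $W_0=1$ elsewhere, and define
\[
\phi_j=\lambda_j\cdot(x-tv_j)-\frac1{2|k_j|}\int_0^tW_0+\gamma_j .
\]
For collision $\nu$, the function $\Phi_\nu=\sum\pm\phi_j$ depends only on $t$, and $\Phi_\nu'=d_\nu(w_\nu-W_0)$. We choose the constants $\gamma_j$ successively so that $\Phi_\nu=0$ on $I_\nu$.

For a large integer $\mu$ let $W=\mu W_0+V/\tau$, which is positive. Put
\[
z^a_{k_j}=\tau^{-1/2}e^{i\mu\phi_j}b_j,
\]
and let all other components of $z^a$ vanish. By (G1) and (G2), $R(z^a)$ consists of the terms $P_j(z^a)z^a_{k_j}$, the interaction terms of the collisions, each with multiplicity six, and the terms $(z^a_{k_j})^3$ in the components $3k_j$. In view of \eqref{gated}, $z^a$ solves \eqref{planar} up to two kinds of errors: the interaction terms of collision $\nu$ at times outside $I_\nu$, and the third harmonics.

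We write Duhamel's formula with the evolution of $\partial_t+v_k\cdot\nabla+i\mu W_0/(2|k|)$, which is isometric on $\mathcal X$. Along the characteristics, the errors have piecewise smooth amplitudes independent of $\mu$, and piecewise linear phases with the nonzero slopes
\[
\pm\mu\, d_\nu(w_\nu-W_0)\qquad\text{and}\qquad-\frac{4\mu W_0}{3|k_j|},
\]
respectively. Their integrals are therefore $O(1/\mu)$. By Lemma \ref{gron}, the solution of \eqref{planar} with initial value $z^a(0)$ exists on $[0,T]$ and is within $O(1/\mu)$ of $z^a$. We fix $\mu$ so that \eqref{eff} holds. A last application of Lemma \ref{gron} allows us to replace $W$ by a smooth positive function close to it in $L^1(0,T;C(\T^2))$.
\end{proof}

\subsection{Generation of the potential}

We return to $\T^3$ and regard $k\in\mathbb K$ and $v_k$ as horizontal vectors. Fix $p\in\Z^3$ with $p_3=1$ and $|p|>T$, and let $v_0=p/|p|$. For $\kappa>0$ we couple $z$ to an auxiliary wave
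\[
H(t,x,\theta)=\sum_{j\ \mathrm{odd}}h_j(t,x)e^{ij\theta},\qquad h_{-j}=\bar h_j,
\]
through the system
\begin{align}
2|k|\Big(\partial_t+v_k\cdot\nabla+\frac a2\Big)z_k
&=-i\Big(R_k(z)+6z_k\sum_{j>0}|h_j|^2\Big),\label{main}\\
2\kappa|p|j\Big(\partial_t+v_0\cdot\nabla+\frac a2\Big)h_j
&=-i\Big((H^3)_j+6h_j\sum_k|z_k|^2\Big),\qquad j>0.\label{aux}
\end{align}
Here $(H^3)_j$ is the $j$-th Fourier coefficient in $\theta$. Put
\[
\mathcal E(t)=\sum_k|k|^2\|z_k(t)\|_{L^2(\T^3)}^2
+\kappa^2|p|^2\sum_{j>0}j^2\|h_j(t)\|_{L^2(\T^3)}^2 .
\]

\begin{proposition}\label{prop-aux}
For every small $\kappa>0$, system \eqref{main}--\eqref{aux} has a solution on $[0,T]$, continuous with values in
\[
\ell^1(\mathbb K;C^2(\T^3))\times C^2(\T^3;H^1(\T)),
\]
such that $\mathcal E(T)>(1-\eps)^3\mathcal E(0)$. Its initial data are smooth, and only finitely many $z_k(0)$ are nonzero.
\end{proposition}

\begin{proof}
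Since $\int H^3\partial_\theta H\,d\theta=0$, equation \eqref{aux} implies
\begin{equation}\label{cons}
(\partial_t+v_0\cdot\nabla+a)\sum_{j>0}j^2|h_j|^2=0 .
\end{equation}
For $z=0$, \eqref{aux} is an ordinary differential equation in $H^1(\T)$ along each ray of velocity $v_0$. Its solutions are global by \eqref{cons}. They remain smooth in $\theta$ if they are so at one time, because dividing by $j$ gains a derivative. Let $\tilde H$ be the solution on $\R\times\T^2\times[-3,3]$ with
\[
\tilde h_1=\sqrt{W/6},\qquad \tilde h_j=0\ \ (j>1)\qquad\text{on }x_3=0 .
\]
Let $\chi_1(x_3)$ be a cut-off supported in $]-3,3[$ and equal to $1$ on $[-2,2]$. Let $0\le\chi_0\le1$ be a cut-off supported in $]-1,1[$ and equal to $1$ on $[\eps-1,1-\eps]$. With $\delta=\kappa^{3/2}$ we take
\[
H(0)=\chi_1(x_3)\tilde H(0),\qquad z_k(0)=\chi_0(x_3/\delta)\,z_k^0(x').
\]
There is a local solution in $\ell^1(\mathbb K;C(\T^3))\times C(\T^3;H^1(\T))$. As long as it exists, $z$ is supported in the layer $|x_3|\le\delta$. By \eqref{cons}, $\sum j^2|h_j|^2$ is bounded independently of $\kappa$, and so is $\sum j^2|\tilde h_j|^2$ on bounded time intervals.

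Consider a ray of velocity $v_0$ through a point of the layer at a time $t\le T$. Its vertical speed is $1/|p|<1/T$. So it starts where $\chi_1=1$, and $H=\tilde H$ along it until it is in the layer. It stays there for a time at most $2\delta|p|$. Along the ray, the derivatives of $\sum|h_j|^2$ and $\sum|\tilde h_j|^2$ are $O(1/\kappa)$; the last term of \eqref{aux} does not contribute, as it only rotates phases. Consequently
\[
6\sum_{j>0}|h_j(t,x)|^2=W(t,x')+O(\delta/\kappa)=W(t,x')+O(\kappa^{1/2})
\quad\text{for }|x_3|\le\delta .
\]
Also $a=a^0+O(\delta)$ in the layer. By Lemma \ref{gron}, $z$ stays within $O(\kappa^{1/2})$ of the solution of \eqref{planar} evaluated at $\chi=\chi_0(x_3/\delta)$. Hence $(z,H)$ exists on $[0,T]$. Its first and second derivatives in $x$ solve, successively, linear systems with bounded coefficients, which gives the stated regularity.

The contribution of $H$ to $\mathcal E$ is $O(\kappa^2)=o(\delta)$. Thus, with $\mathcal E^0=\sum|k|^2\|z^0_k\|^2_{L^2(\T^2)}$,
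\[
\mathcal E(0)\le2\delta\,\mathcal E^0+o(\delta),\qquad
\mathcal E(T)\ge2\delta(1-\eps)^2\mathcal E^0
\]
for small $\kappa$. The second inequality follows by keeping finitely many terms on the left of \eqref{eff} and integrating over $|x_3|\le(1-\eps)\delta$.
\end{proof}

\subsection{Conclusion of Theorem \ref{th2}}

Fix a small \emph{transcendental} $\kappa$ and the solution of Proposition \ref{prop-aux}. For a large integer $N$ let $N'=\lfloor\kappa N\rfloor$. For $m\in\Z^3$ put
\[
\kk_N(m)=(m_1,m_2,0)+\frac{N'}Nm_3\,p,\qquad \kk(m)=\lim_{N\to\infty}\kk_N(m).
\]
Since $p_3\ne0$, there is $c>0$ such that $|\kk_N(m)|\ge2c$ for all $m\ne0$ and large $N$. We look for a solution of \eqref{eq} of the form
\begin{equation}\label{ansatz}
u(t,x)=\sqrt N\,U\big(t,x,Nx_1,Nx_2,N'p\cdot x\big),
\end{equation}
where $U(t,x,y)$ is a real function on $[0,T]\times\T^3\times\T^3$. We denote the frequencies dual to $(x,y)$ by $(\xi,m)$, and allow only those $m$ whose coordinates have odd sum. This restriction is preserved by cubing and excludes $m=0$.

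Let $\Lambda$ be the Fourier multiplier $|\xi+N\kk_N(m)|$. It suffices to solve
\[
U_{tt}+\Lambda^2U+U+NU^3+aU_t=0 .
\]
Put $\Omega=\max(\Lambda,\sqrt N)$ and $Z=\frac12(U+i\Omega^{-1}U_t)$. Then $U=Z+\bar Z$, and the equation becomes $Z_t+i\Omega Z=F(Z)$, where
\[
F(Z)=-\frac{iN}2\Omega^{-1}U^3-\frac12\Omega^{-1}a\,\Omega(Z-\bar Z)
+\frac i2\Omega^{-1}(\Omega^2-\Lambda^2-1)U .
\]
The factor $N/\Omega$ is not uniformly bounded. To compensate, we introduce the multiplier
\[
w=\exp\big(\eps_N(T-t)|\xi|^\alpha\big),\qquad\eps_N=1/\log N ,
\]
and the unknown $Y=wZ$. It has to satisfy
\begin{equation}\label{duh}
Y(t)=e^{-tL}Y(0)+\int_0^te^{-(t-s)L}G(s,Y(s))\,ds,
\end{equation}
with $L=i\Omega+\eps_N|\xi|^\alpha$ and $G(t,Y)=wF(w^{-1}Y)$. We work in the Wiener algebra $\mathcal A$ of absolutely convergent Fourier series, and use the algebra norms
\[
\|Y\|_t=\sum_{\xi,m}\ \sup_{0\le s\le t}|\hat Y(s,\xi,m)| .
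\]

\smallskip
\noindent\emph{Estimates for $G$.}
We have $w(\xi+\xi')\le w(\xi)w(\xi')$ and $\Omega(\xi',m)\le(1+|\xi-\xi'|)\Omega(\xi,m)$. By Assumption \ref{gev}, the damping term of $G$ is bounded on $\mathcal A$ uniformly in $N$. Split $G=G'+G''$ according as the output frequency satisfies $|\xi|\le cN$ or $|\xi|>cN$.

In the first region $\Omega=\Lambda\ge cN$. So $G'$ is Lipschitz on bounded subsets of $\mathcal A$, uniformly in $N$, and the last term of $F$ contributes $O(1/N)$. In the second region the coefficients of $F$ are $O(\sqrt N)$, while $\operatorname{Re}L\ge\eps_N(cN)^\alpha$. Therefore
\begin{equation}\label{bad}
\Big\|\int_0^{\,\cdot}e^{-(\cdot-s)L}G''(s,Y)\,ds\Big\|_t
\le CN^{\frac12-\alpha}\log N\,\big(\|Y\|_t+\|Y\|_t^3\big),
\end{equation}
and the factor tends to zero because $\alpha>1/2$.

\smallskip
\noindent\emph{The approximate solution.}
Let $f_{(k,0)}=z_k$, $f_{(0,0,j)}=h_j$ for $j>0$, and $f_m=0$ otherwise. Put
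\[
Y^a=\sum_mf_m(t,x)\,e^{i(m\cdot y-N|\kk_N(m)|t)} .
\]
The regularity in Proposition \ref{prop-aux} and the Cauchy--Schwarz inequality show that $\sum_{\xi,m}|\hat f_m(t,\xi)|$ is bounded. Duhamel's formula for \eqref{main}--\eqref{aux} then shows that $\|Y^a\|_T$, which does not depend on $N$, is finite. We claim that $Y^a$ satisfies \eqref{duh}, with $Y(0)=Y^a(0)$, up to an error $o(1)$ in $\|\cdot\|_T$.

By \eqref{bad} we may discard $G''$. Expand the remaining terms in the Fourier coefficients of $Y^a$, $\bar Y^a$ and $a$. The resulting series is dominated uniformly in $N$, so we may pass to the limit term by term. For fixed $(\xi,m)$,
\[
w\to1,\qquad\frac N\Omega\to\frac1{|\kk(m)|},\qquad
L-iN|\kk_N(m)|\to i\,\frac{\kk(m)}{|\kk(m)|}\cdot\xi .
\]
By the Riemann--Lebesgue lemma, the integral of each term tends to zero, uniformly in $t$, unless its limiting time frequency matches $|\kk(m)|$. This removes the part of the damping term that contains $\bar Y^a$. A cubic term can remain only if the space-time frequencies of its three factors add up to $(|\kk(m)|,\kk(m))$.

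These frequencies are horizontal null vectors $\pm(|k|,k,0)$ or vectors $j\kappa\ell_0$, where $\ell_0=(|p|,p)$ and $j$ is odd. Three horizontal factors give $R_k(z)$, and three auxiliary factors give $(H^3)_j$. For mixed terms, note that $\langle\ell_0,\ell\rangle\ne0$ for every nonzero horizontal null vector $\ell$, because $\ell_0$ is null and not parallel to $\ell$. Hence $\ell+(j+j')\kappa\ell_0$ is null only if $j+j'=0$. If $\ell+\ell'+j\kappa\ell_0$ is null, then
\[
\langle\ell+\ell',\ell+\ell'\rangle+2j\kappa\langle\ell_0,\ell+\ell'\rangle=0 .
\]
Both products are algebraic numbers, so both vanish, and this forces $\ell+\ell'=0$. The mixed terms that remain are thus the coupling terms of \eqref{main}--\eqref{aux}. In all the remaining cases the frequencies match exactly for every $N$. The limit is therefore Duhamel's formula for \eqref{main}--\eqref{aux}, which proves the claim.

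For fixed $N$, \eqref{duh} has a local solution with $Y(0)=Y^a(0)$. As long as $\|Y-Y^a\|_t\le1$, the claim and the estimates for $G$ give
\[
\|Y-Y^a\|_t\le o(1)+C\int_0^t\|Y-Y^a\|_s\,ds .
\]
So for large $N$ the solution exists on $[0,T]$, and $\|Y-Y^a\|_T\to0$. The function \eqref{ansatz} is then a bounded real solution of \eqref{eq} with smooth data, and $(u,u_t)\in C([0,T];L^2\times H^{-1})$. By uniqueness for the linear equation with source $-u^3\in C([0,T];L^2)$, it is the finite energy solution.

\smallskip
\noindent\emph{The energy.}
Let $|D|=\sqrt{-\Delta}$. Since $u$ is real and $|u|\le C\sqrt N$,
\[
E=\tfrac12\big\||D|u+iu_t\big\|_{L^2}^2+O(N^2).
\]
The function $|D|u+iu_t$ is obtained from $\sqrt N\,(2\Omega Z+(\Lambda-\Omega)U)$ by the substitution in \eqref{ansatz}, and $|\Lambda-\Omega|\le\sqrt N$. As the data are smooth, $N^{-1}\Omega Z(0)$ converges in $\mathcal A$ to $\sum|\kk(m)|f_m(0)e^{im\cdot y}$. Different $m$ become orthogonal as $N\to\infty$, so
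\[
N^{-3}E(0)\longrightarrow2\,\mathcal E(0).
\]
At time $T$ we have $Z=Y$. For fixed $(\xi,m)$, the Fourier coefficient of $|D|u+iu_t$ at the frequency $\xi+N\kk_N(m)$ has modulus
\[
2N^{3/2}\big(|\kk(m)|\,|\hat f_m(T,\xi)|+o(1)\big).
\]
Indeed, any other pair $(\xi',m')$ giving the same frequency has $|\xi'-\xi|\ge2cN$, and these pairs contribute $o(1)$ in total. Bessel's inequality yields $\liminf N^{-3}E(T)\ge2\,\mathcal E(T)$.

Thus $E(0)\to\infty$, and $E(T)>(1-\eps)^3E(0)$ for large $N$. Since $\eps$ is arbitrary, Theorem \ref{th2} is proved. \qed

\subsection{Proof of Corollary \ref{cor}}

(i) Sufficiency is Theorem \ref{th1}. If uniform decay holds, then $K$ has a multiplier $q'$ by Theorem \ref{th2}. As $J$ is closed and $J\ne\T$, there is a smooth function $q_3$ on $\T$ with positive derivative on $J$. Then $(q'(x'),q_3(x_3))$ is a multiplier for $K\times J$.

(ii) Let $A=(0,0)$ and $B=\frac{2\pi}3(1,1)$ in $\T^2$. Let $\Gamma$ be the union of the three segments from $A$ to $B$ with displacement vectors
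\[
e_1=\tfrac{2\pi}3(1,1),\qquad e_2=\tfrac{2\pi}3(-2,1),\qquad e_3=\tfrac{2\pi}3(1,-2).
\]
Its lift to the plane is a honeycomb. For every vector field $q$ on $\T^2$,
\[
\sum_{i=1}^3\int_0^1\nabla q|_{A+se_i}(e_i,e_i)\,ds=\big(q(B)-q(A)\big)\cdot(e_1+e_2+e_3)=0,
\]
so no compact set containing $\Gamma$ has a multiplier.

The three segments have different directions, and each covers only one third of a closed geodesic. Hence $\Gamma$ contains no complete geodesic, and by compactness neither does a small closed neighborhood $K$ of $\Gamma$. Take $a$ as in Assumption \ref{gev} with zero set $K\times[-1,1]$. A complete geodesic in this set would be horizontal and would project into $K$. So Assumption \ref{gcc} holds, and Theorem \ref{th2} applies. \qed

\subsection{Further Remarks}

In the example just given, each solution decays exponentially, by Theorem \ref{thJL}. What fails is the uniformity: the time needed to halve the energy is bounded on every bounded set of data, but is unbounded on the whole energy space.

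We have not proved that Assumption \ref{mc} is necessary for every manifold and every damping. The construction uses flatness to keep the resonances exact, and it uses the third direction to let the auxiliary wave cross the plane of the net only once. The Hahn--Banach step of Lemma \ref{net} is valid on any compact manifold: Assumption \ref{mc} fails exactly when $\M_0$ supports a nonzero, positive semidefinite, divergence-free tensor measure. We conjecture that such a measure always prevents uniform decay.

\end{document}
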